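\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\fl}[1]{\lfloor{#1}\rfloor}
\newcommand{\ce}[1]{\lceil{#1}\rceil}
\newcommand{\sz}[1]{\langle{#1}\rangle}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}\def\Q{\mathbb Q}
\def\w{\omega}\def\e{\varepsilon}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cK{\mathcal K}\def\cN{\mathcal N}\def\cP{\mathcal P}
\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cY{\mathcal Y}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Bi-infinite geodesics in every dimension]{Non-existence of bi-infinite geodesics in the corner growth model in every dimension}
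\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{bi-infinite geodesic, corner growth model, last-passage percolation, higher dimensions}
\subjclass[2020]{60K35, 60K37}

\begin{abstract}
We prove that directed last-passage percolation on $\Z^d$ has no nontrivial bi-infinite geodesics, for every $d\ge2$. The weights are i.i.d.\ with uniformly exponential tails. They may have atoms, provided the sites of maximal weight are subcritical for oriented percolation. This includes exponential, geometric, Gaussian and all bounded continuous weights. Nothing is assumed about the limit shape or the fluctuations. The proof combines an entropy inequality, necklace splitting, an induction on scales and convex geometry.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Bi-infinite geodesics beyond the plane}
In first-passage percolation (FPP) and directed last-passage percolation (LPP), random weights on a lattice single out optimal paths, called geodesics. Furstenberg asked whether a path that is infinite in both directions can be optimal between every two of its points \cite{kesten}. For planar LPP with exponential weights, Basu, Hoffman and Sly \cite{BHS} showed that only the horizontal and vertical lines have this property. Bal\'azs, Busani and Sepp\"al\"ainen \cite{BBS} gave a second proof, based on the stationary version of the model. A solution for planar FPP with general continuous weights was recently posted by OpenAI \cite{openai}.

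These proofs depend on the fact that two planar paths cannot exchange sides without meeting. In three or more dimensions geodesics have no such order, and no exactly solvable model is known. The present paper extends the theorem of \cite{BHS,BBS} to all dimensions and to a general class of weights.

\subsection{Main result}
Let $d\ge2$ and let $\w=(\w_x)_{x\in\Z^d}$ be i.i.d.\ real weights. A \emph{path} $\pi=(x_k)_{k=0}^n$ has steps $x_{k}-x_{k-1}\in\{e_1,\dots,e_d\}$. For $u\le v$, the last-passage value of the \emph{corner growth model} is
\[
G_{u,v}=\max_{\pi:\,u\to v}\w(\pi),\qquad \w(\pi)=\sum_{k=1}^n\w_{x_k}.
\]
Every maximizing path is a \emph{geodesic}. The omission of the initial weight has no effect on this notion. A \emph{bi-infinite geodesic} is a path $(x_k)_{k\in\Z}$ whose finite segments are all geodesics. It is \emph{nontrivial} if it is not a line parallel to a coordinate axis. Equivalently, it \emph{turns} at some vertex, which means that the steps into and out of that vertex differ.

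Our tail assumption is that for some $a,t_0>0$,
\be\label{tail}
\E e^{-a\w_0}<\infty\qquad\text{and}\qquad \P(\w_0>t+t_0)\le\tfrac12\P(\w_0>t)\quad\text{for all }t\ge t_0.
\ee
It holds for every bounded distribution, every log-concave density, and the gamma, geometric and Poisson distributions. Let $p_{\max}=\P(\w_0=\operatorname{ess\,sup}\w_0)$. This is zero if the weights are continuous or unbounded above. Let $p_c(d)$ be the critical probability of oriented site percolation on $\Z^d$. The \emph{level} of $x$ is $\ell(x)=x_1+\dots+x_d$. Define
\[
W_N=\{\text{some geodesic from level $-N$ to level $N$ turns at the origin}\}.
\]

\begin{theorem}\label{th:main}
Let $d\ge2$. Assume \eqref{tail} and $p_{\max}<p_c(d)$. Then almost surely every bi-infinite geodesic is a line parallel to a coordinate axis. Moreover, there are constants $C,\beta>0$ such that $\P(W_N)\le CN^{-\beta}$ for all $N\ge1$.
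\end{theorem}

The threshold $p_c(d)$ is sharp. If $p_{\max}>p_c(d)$, then almost surely there is a nontrivial bi-infinite path of maximal weights, and such a path is a geodesic. The complete statement one would hope for is that, for arbitrary i.i.d.\ weights, nontrivial bi-infinite geodesics exist exactly when the maximal weights percolate. We do not settle the critical case $p_{\max}=p_c(d)$ or weights that violate \eqref{tail}. Our exponent $\beta$ is not explicit.

\subsection{Related work}
The method of \cite{BBS} was extended in the plane to geometric weights in \cite{GJR} and to the inverse-gamma polymer in \cite{BS}. Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} have announced an adaptation of \cite{openai} to the planar corner growth model with general weights.

For $d\ge3$ the closest results concern FPP. Brito, Damron and Hanson \cite{BDH} excluded doubly infinite paths from the geodesic graphs of a fixed direction. Alexander \cite{alex23} excluded all bi-infinite geodesics under unproven hypotheses: uniform curvature of the limit shape, a standard deviation that grows approximately as a power, and exponential tails on the scale of that standard deviation. As in \cite{alex23,BHS}, our last step shows that long geodesics are sparse. We prove the fluctuation estimates that this requires, and a volume argument takes the place of curvature. The same argument covers directions close to the boundary of the orthant.

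Several ingredients have earlier sources. Section \ref{s:mom} raises weights at random sites, in an adapted version of a perturbation of Bates and Chatterjee \cite{BC}. Its one-site estimate is a variant of the modified logarithmic Sobolev inequality of Bobkov and Ledoux \cite{BL}. Lemma \ref{lm:two}(iii) is a rate of convergence bound of the kind introduced by Alexander \cite{alex97}. Its proof cuts and rearranges a path by a Borsuk--Ulam type theorem, an idea used by Burago \cite{burago} for periodic metrics. Bounding the number of disjoint geodesics with the van den Berg--Kesten inequality follows \cite{BHS}.

\subsection{Notation and conventions}
The $\ell^1$ norm is $|x|$. Inequalities and integer parts of vectors are coordinatewise, and $t^\pm=(\pm t)\vee0$. Positive constants $c,C$ depend only on $d$ and the weight distribution, and may change from line to line.

The hypotheses of Theorem \ref{th:main} are in force throughout. They pass to coordinate sublattices, because $p_c(d)$ is nonincreasing in $d$. Adding a constant to the weights does not change geodesics, so we assume $\E\w_0=0$. After enlarging $t_0$, the second condition in \eqref{tail} holds for all $t\ge0$. Fix $b$ with $0<\P(\w_0>b)<p_c(d)$. A site $x$ is \emph{high} if $\w_x>b$ and \emph{low} otherwise. For $x\ne y$, write $x\leadsto y$ if there is a path from $x$ to $y$ whose interior vertices are all high.

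\section{Outline of the proof}\label{s:outline}

Let $\gamma^{u,v}$ be the geodesic from $u$ to $v$ whose sequence of steps is lexicographically first. We call it the \emph{selected} geodesic. Every segment of a selected geodesic is selected.

\begin{theorem}\label{th:turn}
There is $\alpha>0$ such that, for $N\ge3$, the probability that some selected geodesic from level $-N$ to level $N$ turns at the origin is at most $C(\log N)^CN^{-\alpha}$.
\end{theorem}

The input to this theorem is a description of the fluctuations. By \cite{martin}, the limit $g(z)=\lim_k k^{-1}\E G_{0,\fl{kz}}$ exists and is concave, homogeneous and continuous on $\R_{\ge0}^d$. We have $0\le g(z)\le C|z|$ and $g(e_i)=0$. Superadditivity gives $\E G_{0,x}\le g(x)$. A \emph{tilt} is a vector $h$ such that
\[
\delta(z)=h\cdot z-g(z)
\]
is nonnegative on $\R^d_{\ge0}$ and vanishes at some $\xi$ with $|\xi|=1$. Then $h\ge0$, and $\delta$ is convex and homogeneous. For every $z\in\R^d_{>0}$ there is a tilt with $\delta(z)=0$. Given a tilt, put
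\[
X(\pi)=\w(\pi)-h\cdot(x_n-x_0),\qquad X_{u,v}=G_{u,v}-h\cdot(v-u),\qquad X(x)=X_{0,x}.
\]
Thus $\E X(x)\le-\delta(x)\le0$. No constant in this paper depends on $h$.

\begin{theorem}\label{th:fl}
There is $\alpha>0$ such that for each tilt $h$ there is a nondecreasing function $\sigma=\sigma_h:[1,\infty)\to[1,\infty)$ with $\sigma(1)\le C$ and the following properties.
\begin{enumerate}[{\rm(i)}]
\item $c(n/m)^\alpha\le\sigma(n)/\sigma(m)\le C(n/m)^{1/2}$ for $1\le m\le n$.
\item For $n\ge2$, $t\ge0$ and $x\in\Z^d_{\ge0}$ with $|x|\le n$,
\[
\P\bigl\{X(x)\ge-\tfrac12\delta(x)+t\sigma(n)\bigr\}+\P\bigl\{X(x)\le-t(\delta(x)+\sigma(n)\log n)\bigr\}\le Ce^{-ct}.
\]
\item $\P\{X(x)\le-c\sigma(|x|)\}\ge c(\log|x|)^{-2}$ for $x\in\Z^d_{\ge0}$ with $|x|\ge C$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:main}, assuming Theorem \ref{th:turn}]
Let $N$ be large. By \eqref{decay}, outside an event of probability $N^{-1}$, every geodesic that realizes $W_N$ has a low vertex $x$ before the origin and a low vertex $x'$ after it, with $|x|,|x'|\le C\log N$. Because of the turn, $x'-x$ is not parallel to an axis.

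Fix such a pair $x,x'$ and resample their two weights. With probability $\P(\w_0>b)^2$ both become high. Then every geodesic with the endpoints of the original one passes through both $x$ and $x'$. In particular, the selected geodesic turns between them. The resampled environment has law $\P$. Sum over $x$, $x'$ and the location of this turn, and apply Theorem \ref{th:turn} with $\fl{N/2}$. This gives $\P(W_N)\le N^{-1}+C(\log N)^CN^{-\alpha}$.

A bi-infinite geodesic that turns at the origin realizes every $W_N$. Hence almost surely there is none, and the same holds at every other vertex.
\end{proof}

\begin{proof}[Sketch of the proof of Theorem \ref{th:fl}]
The main point is the lower bound in (i). Suppose $\sigma$ stays of order $s$ over a long range of scales. Then $X$ stays of order $s$ along a long geodesic. A local modification of moderate cost adds $s$ to this profile from a prescribed place onward, and does not move the geodesic elsewhere. But a bounded sequence has very few places where such a step is visible on many scales, and this gives a contradiction.
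\end{proof}

\begin{proof}[Sketch of the proof of Theorem \ref{th:turn}]
Geodesics of length of order $n$ whose endpoints vary over a set of the form $\{\delta\le\sigma(n)\}$ have only $(\log n)^C$ different middle parts. If this set is small, then its polar set is large. Packing polar sets in the space of tilts bounds the density of turns by $(\log n)^C/\inf_h\sigma_h(n)$.
\end{proof}

Sections \ref{s:mom} and \ref{s:cg} contain the tools. Theorem \ref{th:fl} is proved in Section \ref{s:growth} and Theorem \ref{th:turn} in Section \ref{s:turn}. The appendices collect auxiliary facts.

\section{Comparison of exponential moments}\label{s:mom}

A \emph{path maximum} is a variable $V=\max_{\pi\in\Pi}\{\w(\pi)+c_\pi\}$, where $\Pi$ is a finite nonempty set of paths and the $c_\pi$ are real constants. Put $\Lambda_V(\lambda)=\log\E e^{\lambda(V-\E V)}$.

\begin{theorem}\label{th:mom}
There are $\lambda_0,c_0\in(0,1)$ and $C_0\ge1$ such that every path maximum satisfies
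\[
\Lambda_V(\lambda)\le C_0\lambda^2\bigl(1+\mu^{-2}\Lambda_V(\mu)\bigr)\qquad\text{for }0<\mu\le\lambda_0,\ |\lambda|\le c_0\mu .
\]
\end{theorem}

\begin{proof}
Let $\nu$ be the law of $\w_0$. Decrease $a$ so that $e^{at_0}<2$. Then $\E e^{a|\w_0|}<\infty$. We take $\lambda_0\le a/4$. Enumerate the sites of a box that contains the paths of $\Pi$ in order of nondecreasing level. Let $\cF_{<x}$ and $\cF_{\le x}$ be the corresponding $\sigma$-algebras. Let $\gamma$ be the first maximizer in a fixed ordering of $\Pi$, and write $x\in\gamma$ if $x$ is a noninitial vertex of $\gamma$. For $|\lambda|\le\lambda_0$ let $d\Q\propto e^{\lambda V}d\P$, and put
\[
q_x=\Q(x\in\gamma\mid\cF_{\le x}),\qquad p_x=\Q(x\in\gamma,\ \w_x\le b\mid\cF_{<x}),\qquad S(\lambda)=\sum_x\E^\Q p_x^2 .
\]

\emph{Step 1.} We show that
\be\label{qp}
\sum_x\E^\Q q_x^2\le C(S(\lambda)+1).
\ee
The function $V$ is $1$-Lipschitz in each weight. So under $\Q$, the conditional density of a weight with respect to $\nu$, given all the others, is at most $e^{|\lambda t|}/\E e^{-|\lambda\w_0|}$. If $\lambda_0$ is small, each site is therefore high with conditional probability at most some fixed $p'<p_c(d)$. By stochastic domination and \eqref{decay}, $\Q(x\leadsto y\mid\cF_{\le x})\le Ce^{-c|y-x|}$.

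Let $l_y$ and $l'_y$ be the conditional $\Q$-probabilities that $\gamma$ ends at $y$, given $\cF_{<y}$ and $\cF_{\le y}$ respectively. If $x\in\gamma$ is not the last vertex, consider the first later vertex $y$ of $\gamma$ that is low or last. Since $\{x\leadsto y\}\in\cF_{<y}$,
\[
q_x\le l'_x+\sum_y\E^\Q\bigl[\mathbf 1\{x\leadsto y\}(p_y+l_y)\bigm|\cF_{\le x}\bigr].
\]
The conditional Cauchy--Schwarz inequality gives, in $L^2(\Q)$,
\[
\|q_x\|_2\le\|l'_x\|_2+C\sum_ye^{-c|y-x|}(\|p_y\|_2+\|l_y\|_2).
\]
Both $\sum_y\|l_y\|_2^2$ and $\sum_y\|l'_y\|_2^2$ are at most $1$. Young's convolution inequality gives \eqref{qp}.

\emph{Step 2.} Fix $x$ and condition on $\cF_{<x}$. The $\Q$-law of $\w_x$ is $\rho\,d\nu$, where $\rho(t)\propto\E[e^{\lambda V}\mid\cF_{<x},\w_x=t]$. Let $q(t)$ be the value of $q_x$ when $\w_x=t$. Both functions are defined for all real $t$ by integrating over the later weights. As a function of $\w_x$, the variable $V$ is convex with slope $\mathbf 1\{x\in\gamma\}$. Hence $(\log\rho)'=\lambda q$ almost everywhere, and $e^{-\lambda t}\rho(t)q(t)$ is nondecreasing. With $\varphi=\rho q^2$ it follows that
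\be\label{phi}
ce^{-|\lambda t|}\le\rho(t)\le Ce^{|\lambda t|},\qquad \varphi(t')\le e^{3|\lambda|(t-t')}\varphi(t)\quad\text{for }t'\le t.
\ee
Both $\sqrt{\rho(t)}\,|\log(\rho(t)/\rho(0))|$ and $|\sqrt{\rho(t)}-\sqrt{\rho(0)}|$ are at most $|\lambda|J(t)$, where
\[
J(t)=\Bigl|\int_0^te^{|\lambda||t-t'|}\sqrt{\varphi(t')}\,dt'\Bigr|.
\]

We claim that $\int J^2d\nu\le C\int\varphi\,d\nu$. For $t>0$, Cauchy--Schwarz gives $J(t)^2\le C\int_0^te^{a(t-t')}\varphi(t')\,dt'$. For $t'\ge0$, assumption \eqref{tail} gives
\[
\E[e^{a(\w_0-t')};\,\w_0>t']\le C\P(\w_0>t')\le 2C\P(t'<\w_0\le t'+t_0).
\]
By Fubini's theorem and \eqref{phi},
\[
\int_{t>0}J^2d\nu\le C\int_0^\infty\E[\varphi(\w_0);\,t'<\w_0\le t'+t_0]\,dt'\le C\int\varphi\,d\nu .
\]
For $t\le0$ we have $J(t)^2\le t^2e^{3|\lambda t|}\varphi(0)$. Also $\varphi(0)\le C\int\varphi\,d\nu$, because $\P(0<\w_0\le t_0)>0$. This proves the claim.

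Now $\int\rho\log\rho\,d\nu\le\int[\rho\log(\rho/\rho(0))-\rho+\rho(0)]\,d\nu$, and $y\log y-y+1\le y\log^2y+3(1-\sqrt y)^2$ for $y>0$. Therefore
\be\label{onesite}
\int\rho\log\rho\,d\nu+\int\rho\log^2\frac{\rho}{\rho(0)}\,d\nu\le C\lambda^2\int\varphi\,d\nu=C\lambda^2\,\E^\Q[q_x^2\mid\cF_{<x}].
\ee

\emph{Step 3.} Let $\eta\in[0,1]$. Sample $\w$ from $\Q$ and, independently, $\tilde\w$ from $\P$. Independently for each $x$, put $\w'_x=\w_x\vee\tilde\w_x$ with probability $\eta p_x(\w)$, and $\w'_x=\w_x$ otherwise. Evaluating $\w'$ along $\gamma(\w)$ gives
\be\label{gain}
\E V(\w')\ge\E^\Q V+\eta S(\lambda)\,\E(\w_0-b)^+ .
\ee
Given the earlier coordinates of $\w$ and $\w'$, the density of $\w'_x$ is $\tilde\rho=\rho+\eta p_x(\hat\rho-\rho)$, where $\hat\rho\le\rho+1$ is the density of the maximum. By \eqref{phi}, $\int(\hat\rho-\rho)^2\rho^{-1}d\nu\le C$. Write
\[
\int\tilde\rho\log\tilde\rho\,d\nu=\int\tilde\rho\log\frac{\tilde\rho}{\rho}\,d\nu+\int\rho\log\rho\,d\nu+\eta p_x\int(\hat\rho-\rho)\log\frac\rho{\rho(0)}\,d\nu .
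\]
The first term is at most $\int(\tilde\rho-\rho)^2\rho^{-1}d\nu\le C\eta^2p_x^2$. Bound the other two by \eqref{onesite} and Cauchy--Schwarz. The chain rule, convexity of relative entropy and \eqref{qp} then give
\be\label{ent}
H(\text{law of }\w'\mid\P)\le C\eta^2S(\lambda)+C\lambda^2(S(\lambda)+1).
\ee

Write $\Lambda=\Lambda_V$ and $S^*=1+\sup_{|\lambda|\le c_0\mu}S(\lambda)<\infty$, and let $|\lambda|\le c_0\mu$. For $\eta=0$, \eqref{ent} says that $0\le\lambda\Lambda'(\lambda)-\Lambda(\lambda)\le C\lambda^2S^*$. Integrating $(\Lambda/\lambda)'$ gives
\be\label{herbst}
\Lambda(\lambda)\le C\lambda^2S^*,\qquad|\Lambda'(\lambda)|\le C|\lambda|S^*.
\ee
Next let $\eta$ be a small constant times $\mu$. Insert \eqref{gain} and \eqref{ent} in the entropy inequality $\Lambda(\mu)\ge\mu(\E V(\w')-\E V)-H(\text{law of }\w'\mid\P)$. Since $\E^\Q V-\E V=\Lambda'(\lambda)$, we get $\Lambda(\mu)\ge c\mu^2S(\lambda)-Cc_0\mu^2S^*$. Take the supremum over $\lambda$ and choose $c_0$ small. Then $S^*\le C(1+\mu^{-2}\Lambda(\mu))$, and \eqref{herbst} completes the proof.
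\end{proof}

Decrease $\lambda_0$ so that $C_0\lambda_0^2\le\frac12$, and put $\theta_0=c_0\wedge(2C_0)^{-1}$. For $x\in\Z^d_{\ge0}$ let
\[
M_\lambda(x)=\log\E e^{\lambda X(x)},\qquad\Delta(x)=-\E X(x)\ge\delta(x).
\]
For $\lambda>0$ the function $M_\lambda$ is superadditive. Since $M_\lambda(x)=\Lambda_{X(x)}(\lambda)-\lambda\Delta(x)$, Theorem \ref{th:mom} gives, for $0<\mu\le\lambda_0$ and $0<\theta\le\theta_0$,
\begin{align}
M_{\theta\mu}(x)&\le C_0\theta^2(1+M_\mu(x)^+)-\tfrac12\theta\mu\Delta(x),\label{M+}\\
M_{-\theta\mu}(x)&\le C_0\theta^2(1+M_\mu(x)^+)+2\theta\mu\Delta(x).\label{M-}
\end{align}

\section{Coarse graining}\label{s:cg}

Fix a tilt $h$ and a large parameter $L$. Constants do not depend on $L$ until its value is fixed, after Proposition \ref{pr:ind}. Define the \emph{size} of a random variable $Z$ by
\[
\sz Z=\inf\{y>0:\E e^{LZ/y}\le e^L\}.
\]
The size is monotone, positively homogeneous and, by H\"older's inequality, subadditive. If $y>0$ and $\sz Z\le y$, then $\E Z\le y$ and $\P(Z\ge(1+t)y)\le e^{-tL}$. If $\E e^{\lambda Z}\le e^H$ with $\lambda>0$ and $H\ge L$, then $\sz Z\le H/\lambda$. In particular,
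\be\label{max}
\sz{\max\nolimits_{i\le k}Z_i}\le(1+L^{-1}\log k)\max\nolimits_{i\le k}\sz{Z_i}.
\ee
The function in Theorem \ref{th:fl} will be
\[
\sigma(r)=\frac L{\lambda_0}\vee\max\bigl\{\sz{X(x)}:x\in\Z^d_{\ge0},\ |x|\le r\bigr\}.
\]
A union bound over paths gives $M_{\lambda_0}(x)\le C|x|$, so $\sigma(r)\le C(L+r)$.

To a pair $(r,s)$ of positive numbers we attach the convex bodies
\[
\cK=\{z\in\R^d_{\ge0}:|z|/r+\delta(z)/s\le1\},\qquad\cB=\cK-\cK .
\]
Let $\|\cdot\|$ be the norm with unit ball $\cB$. Then $|\ell(z)|\le r\|z\|$ and $|z|\le2r\|z\|$ for all $z$, while $\|z\|\le|z|/r+\delta(z)/s$ for $z\ge0$. The centroid $o$ of a convex body $\cK\subset\R^d$ satisfies $o-\cK\subset d(\cK-o)$. With $\zeta=3(d+1)o$ this gives
\be\label{centroid}
\zeta+3\cB\subset3(d+1)\cK.
\ee
The \emph{connector} of the pair is $p=\fl\zeta$. By \eqref{centroid}, $u\le v$ for all lattice points $u\in\cB$ and $v\in p+\cB$. The \emph{connection cost} is
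\[
Y=\max\{X_{u,v}^-:u,v\in\Z^d,\ u\in\cB,\ v\in p+\cB\}.
\]
Note that $|p|\le3(d+1)r$ and $\delta(p)\le\Delta(p)\le\sz Y$.

Let $\cN\ni0$ be a maximal subset of $\Z^d$ with pairwise $\|\cdot\|$-distances greater than $1$. The \emph{cells} $a+\cB$, $a\in\cN$, cover $\Z^d$. A ball of radius $t$ contains at most $(2t+1)^d$ points of $\cN$.

Put $D=100d^2$. The \emph{trivial pair} $(1/D,1)$ has $\cB\cap\Z^d=\{0\}$, $p=0$ and $Y=0$. In the next lemma, primes mark the objects attached to $(r',s')$.

\begin{lemma}\label{lm:two}
Suppose that $r'\ge Dr\vee1$, $s'\ge D(s\vee\sz Y)$ and $s'\ge\sigma(Dr')$. Let $\Gamma=(r'/r)\vee(s'/s)$ and $\kappa=1+L^{-1}\log\Gamma$.
\begin{enumerate}[{\rm(i)}]
\item The maximum of $X_{u,v}+\frac14s'\|v-u\|'$, over $u\le v$ such that $|v-u|\le2r'$ and at least one of $u,v$ lies in $\cB'$, has size at most $C\kappa s'$.
\item $\sigma(tr')\le C\kappa\sqrt t\,s'$ for all $t\ge1$.
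\item $\sz{X(\fl z+18dp)^-}\le C(\delta(z)+\kappa s')$ for $z\in\R^d_{\ge0}$ with $|z|\le3(d+1)r'$.
\item $\sz{Y'}\le C\kappa^2s'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $D\cB\subset\cB'\subset\Gamma\cB$ and $\|p\|'\le(3d+4)/D$. Put $\lambda=\theta_0L/s'$, so that $\lambda\E Y\le L$. By \eqref{M+} and \eqref{M-},
\be\label{MM}
M_\lambda(x)\le L-\tfrac12\lambda\Delta(x),\qquad M_{-\lambda}(x)\le L+2\lambda\Delta(x)\qquad\text{for }|x|\le Dr'.
\ee
For $x\in\Z^d$ let $X^\square(x)$ be the maximum of $X(\pi)$ over paths from $\cB$ to $x+\cB$, and let $f(x)=\E e^{\lambda X^\square(x)}$. We consider only those $x$ for which such a path exists and $\ell(x)\le Dr'/2$. Then $X_{-p,x+p}\ge X^\square(x)-Y_1-Y_2$, where $Y_1,Y_2$ are translates of $Y$. The Harris and Jensen inequalities give
\be\label{f}
f(x)\le e^{2L+M_\lambda(x+2p)}\le e^{3L-\lambda\delta(x+2p)/2}.
\ee
If $\delta(x+2p)\le js'$, then $\|x+2p\|\le(D+j)\Gamma$. So for each $a\in\Z^d$,
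\be\label{sum}
\sum_{x\in\pm(\cN-a)}\bigl[f(x)^{1/2}+f(x)e^{\lambda\delta(x+2p)/4}\bigr]\le Ce^{3L}\Gamma^d\le e^{C\kappa L}.
\ee

(i) At most $C\Gamma^d$ cells meet $\cB'$. If $u$ and $v$ lie in cells whose centers differ by $x$, then $\|v-u\|'\le\delta(x+2p)/s'+C$. The claim follows from \eqref{sum} by summing over pairs of cells.

(ii) Cut a path from the origin into pieces of length $\ce{r'}$ and a remainder, and sum over the cells of the cut points. Lemma \ref{lm:bk} and \eqref{sum} give $M_\lambda(x)\le Ct\kappa L$ for $|x|\le tr'$. Now apply \eqref{M+} with $\mu=\lambda$ and $\theta=c(t\kappa)^{-1/2}$.

(iii) Let $x^*=\fl z+18dp$ and let $k$ be even. A path from $0$ to $\fl{kz}$ has $k\fl{z_i}$ steps of type $i$, plus a surplus of fewer than $k$. Make each surplus step a separate piece and apply Theorem \ref{th:alon} to the remaining steps. This cuts the path at points $0=y_0,y_1,\dots,y_J$, with $J\le3dk$. The pieces that are not surplus steps form $k$ groups, and each group has total displacement $\fl z$. At least $k/2$ groups have at most $6d$ pieces.

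Choose $a_j\in\cN$ with $y_j\in a_j+\cB$ and $a_0=0$, and put $f_j=f(a_j-a_{j-1})$. Jensen's inequality gives $M_\lambda(p+v-u)\ge-L$ for lattice points $u,v\in\cB$. With \eqref{f} and superadditivity, this yields
\[
f_j\le\exp\{3L+M_\lambda(y_j-y_{j-1}+3p)\}.
\]
For the same reasons, the product of the $f_j$ over a group with at most $6d$ pieces is at most $\exp\{18dL+M_\lambda(x^*)\}$. Use this for $k/2$ groups, and use $f_j\le e^{3L}$ for all other pieces. Every sequence $(a_j)$ that arises in this way therefore satisfies
\[
\prod_jf_j\le\exp\bigl\{CkL+\tfrac k4M_\lambda(x^*)\bigr\}\prod_jf_j^{1/2}.
\]
Sum over these sequences, using Lemma \ref{lm:bk} and \eqref{sum}:
\[
\lambda\E X(\fl{kz})\le M_\lambda(\fl{kz})\le Ck\kappa L+\tfrac k4M_\lambda(x^*).
\]
Divide by $k$ and let $k\to\infty$ to get $M_\lambda(x^*)\ge-4\lambda\delta(z)-C\kappa L$. The two inequalities in \eqref{MM} now give $M_{-\lambda}(x^*)\le16\lambda\delta(z)+C\kappa L$, which proves (iii).

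(iv) Let $u\in\cB'$ and $v\in p'+\cB'$. Choose $a,a'\in\cN$ with $u\in a+\cB$ and $v\in p'+a'+\cB$. Travel along
\[
u\ \to\ a+p\ \to\ p'+a'-p\ \to\ v.
\]
The first and last parts each cost at most a translate of $Y$. The middle part has displacement $\fl z+18dp$, where $z=\zeta'+a'-a-(18d+2)p$. The choice of $D$ gives $\|z-\zeta'\|'\le3$, so $z\in3(d+1)\cK'$ by \eqref{centroid}. Apply (iii), and then \eqref{max} to the at most $C\Gamma^{2d}$ choices of $a,a'$.
\end{proof}

\section{Growth of the fluctuation scale}\label{s:growth}

Let $C_*=4C$, where $C\ge1$ is the constant of Lemma \ref{lm:two}. Call a pair $(r,s)$ \emph{regular} if
\[
\sz Y\le C_*s\qquad\text{and}\qquad\sigma(tr)\le C_*\sqrt t\,s\quad\text{for all }t\ge1 .
\]
Thus the pair $(r',s')$ in Lemma \ref{lm:two} is regular whenever $\Gamma\le e^L$. Call $r$ a \emph{good radius} if, with $s=\sigma(Dr)$, the pair $(r,s)$ is regular and $L^2\le r\le e^s$.

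Fix a good radius $r$ and let $s=\sigma(Dr)$. For any constant $T\ge DC_*^2$ and large $L$, Lemma \ref{lm:two} applies with $(r',s')=(Tr,Ts)$ and $\kappa\le2$. Taking $T=DC_*^2$ in part (i) gives a constant $C_1$ such that
\be\label{Z0}
Z_0=\max\{X_{u,v}+\tfrac14s\|v-u\|:u\in\cB,\ u\le v,\ |v-u|\le Dr\}\ge0\quad\text{satisfies}\quad\sz{Z_0}\le C_1s.
\ee
From now on $T=DC_*^2\vee(4C_1+9)$. Let $U=T\cB\cap\Z^d$. Let $\bar p$ and $\bar Y$ be the connector and connection cost of $(Tr,Ts)$. Then $|\bar p|\le Cr$ and $\sz{\bar Y}\le Cs$. Put
\[
w=\max\{X(\pi):\pi\subset U\}\ge0.
\]

\begin{lemma}\label{lm:rise}
For every $\tau\ge1$ there is a constant $C(\tau)$ such that $\P(w\ge\tau s)\ge e^{-C(\tau)L}$, provided $L$ is large enough in terms of $\tau$.
\end{lemma}

\begin{proof}
Below we choose a large $t_1$ in terms of $\tau$, and then a large $t$ in terms of $\tau$ and $t_1$. Put $\mu=tL/s$ and $\mu_1=t_1L/s$.

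\emph{Case 1: $2\mu>\lambda_0$.} Then $L\le s\le2tL/\lambda_0$. Take $b'$ from Lemma \ref{lm:top} and $n=\ce{C\tau s}$ with $C$ large. For large $L$ we have $n\le L^2\le r$. There is a path from $0$ to $\fl{n\xi}$ such that each of its vertices $x$ satisfies $x\le n'\xi$ and $|n'\xi-x|\le d$ for some $n'\in[0,n]$. Since $h\ge0$, we have $\delta(x)\le g(n'\xi)-g(x)$. This is $o(n)$, uniformly in $\xi$, by the uniform continuity of $g$ on $\{|z|\le1\}$. So for large $L$ the path lies in $2\cK\subset T\cB$. With probability at least $c^n$ its weights all exceed $b'$. Then $w\ge b'(n-d)-ng(\xi)\ge\tau s$.

\emph{Case 2: $2\mu\le\lambda_0$.} Suppose that $\P(w\ge\tau s)<e^{-C(\tau)L}$. Let $\w^*=\max\{|\w_x|:|x|\le2Tr+1\}$. Since $\log r\le s$,
\[
\E e^{2\mu\w^*}\le(Cr^d)^{2\mu/\lambda_0}\le e^{CtL}.
\]
On $\{w\ge\tau s\}$, consider the first level at which some path in $U$ with $X(\pi)\ge\tau s$ ends. Up to that level a path in $U$ gains at most $\tau s$ plus one weight. The later weights are independent of the earlier ones. Hence
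\[
\E e^{\mu w}\le e^{\tau tL}+e^{\tau tL}\,\E[e^{\mu\w^*};\,w\ge\tau s]\;\E e^{\mu w}.
\]
If $C(\tau)$ is large in terms of $\tau$ and $t$, Cauchy--Schwarz gives $\E e^{\mu w}\le2e^{\tau tL}$. By Jensen's inequality, $\E e^{\mu_1w}\le2e^{\tau t_1L}$.

An \emph{exit path} starts in $\cB$, has length at most $Dr$, and ends at its first vertex outside $U$. Let $V$ be the maximum of $-(C_1+2)s$ and of $X(\pi)$ over exit paths. This is a path maximum, the constant being carried by a path of length zero. By \eqref{Z0} and the choice of $T$, $V\le Z_0-(C_1+2)s$, so $\E V\le-2s$. Also $-Cs\le V\le w+\w^*$, so $\Lambda_V(\mu/2)\le C\tau tL$. For large $t$, Theorem \ref{th:mom} gives $\Lambda_V(\mu_1)\le\frac12+C\tau t_1^2L/t\le L$. Thus $\E e^{\mu_1V}\le e^{-L}$.

Let $V^*$ be the maximum of $X(\pi)$ over all paths of length at most $Dr$ that start in $\cB$. Such a path either stays in $U$, or consists of an exit path followed by a path that starts in one of at most $C$ cells. By Lemma \ref{lm:bk},
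\[
\E e^{\mu_1V^*}\le\E e^{\mu_1w}+Ce^{-L}\,\E e^{\mu_1V^*}.
\]
For large $L$ it follows that $M_{\mu_1}(x)\le\tau t_1L+2$ whenever $|x|\le Dr$. If $t_1$ is large, \eqref{M+} with $\theta=1/t_1$ gives $M_{L/s}(x)<L$, and hence $\sz{X(x)}<s$, for all these $x$. Since also $s>L/\lambda_0$, this contradicts $s=\sigma(Dr)$.
\end{proof}

In the next proposition it is essential that $C_2$ does not depend on $A$.

\begin{proposition}\label{pr:grow}
There is an integer $C_2\ge1$ such that, for every $A$ and all $L$ large enough in terms of $A$, every good radius $r$ satisfies $\sigma(e^{C_2L}r)>A\sigma(Dr)$.
\end{proposition}

\begin{proof}
\emph{Step 1. Three regions.} Let $y=8\bar p$. For $u\in\Z^d$ define
\[
U_0=\{u\},\qquad U_k=u+2k\bar p+U\quad(k=1,2,3),\qquad U_4=\{u+y\}.
\]
The set $U$ is symmetric, and by Lemma \ref{lm:rise} it meets more than one level. Also $\bar p-2v\ge0$ for $v\in U$. Hence $U_0,\dots,U_4$ occupy disjoint, increasing ranges of levels. Let $Z$ be the largest of the following quantities:
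\begin{itemize}
\item $X_{v,v'}^-$ for $v\in U_j$, $v'\in U_k$ and $0\le j<k\le4$;
\item $X_{v,v'}$ and $|\w_v|$ for $v\le v'$ in $U_1\cup U_2\cup U_3$.
\end{itemize}
The first kind is bounded by a sum $\Sigma$ of eight translates of $\bar Y$. For the second kind, $X_{v,v'}\le X_{u,u+y}+2\Sigma$. Regularity, \eqref{max} and $\log r\le s$ give $\sz Z\le C_3s$ with $C_3\ge1$. Put $W=16C_3s$.

For a path $\pi$ that starts at $v$, let $\hat X(\pi)=\w_v+X(\pi)$. For $k=1,2,3$ let $w_k$ be the maximum of $\hat X(\pi)$ over paths with both endpoints in $U_k$. As $w_k\le2Z$,
\be\label{wk}
\P(w_k\ge tW)\le e^{-tL}\qquad\text{for }t\ge1.
\ee
Lemma \ref{lm:rise} provides integers $\psi(t)\ge1$ with $\P(w\ge tW)\ge e^{-\psi(t)L}$ for large $L$. Define the constants
\[
k_0=\psi(18)+1,\quad m=k_0^2,\quad t_1=18,\quad t_{j+1}=\psi(t_j)+19,\quad C_4=3\max_{j\le m}\psi(t_j).
\]
Let $n=\ce{40(C_4+1)L}$, $R=3^n$ and $C_2=140(C_4+1)$, so that $R^3\le e^{C_2L}$. We may assume $A\ge DC_*$. Suppose, for a contradiction, that $\sigma(R^3r)\le As$.

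\emph{Step 2. A long geodesic.} Lemma \ref{lm:two} applies with $(r',s')=(R^2r,As)$ and $\kappa\le C$. By its part (iii), the point $z_0=\fl{r'\xi}+18dp$ satisfies $\sz{X(z_0)^-}\le CAs$. Since $\E X(z_0+jy)\le0$ for all $j$, there is $1\le j\le CA+1$ such that $z=z_0+jy$ satisfies
\be\label{incr}
\E X(z)-\E X(z-y)\le s.
\ee
Moreover $\sz{X(z)^-}\le CAs$, and $R|y|\le|z|\le2r'$ for large $L$.

For $1\le i\le R$ let $H_i=X(x)$, where $x$ is the vertex of $\gamma^{0,z}$ on level $i|y|$. Then also $H_i=X(z)-X_{x,z}$. By Lemma \ref{lm:two}(i), $\sz{\max_i|H_i|}\le CAs$. So there is $A'$, which depends on $A$ but not on $L$, such that
\be\label{osc}
\P\{\max\nolimits_i|H_i|>A's\}\le e^{-(C_4+1)L}.
\ee

\emph{Step 3. Modifying one window.} Fix $i\in\{1,\dots,R\}$. The \emph{window} consists of the levels in $((i-1)|y|,i|y|]$. Let
\[
V=\max\{X_{0,u}+X_{u+y,z}:\ell(u)=(i-1)|y|,\ 0\le u\le z-y\}.
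\]
This variable has the law of $X(z-y)$. Choose a maximizer $u$ as a function of the weights outside the window, and place the regions of Step 1 at this $u$. The weights in the window are independent of $u$. We have $X(z)-V\ge X_{u,u+y}\ge-Z$, so \eqref{incr} gives $\E(X(z)-V)^+\le W/8$. Hence with probability at least $3/4$,
\be\label{good}
Z\le W\qquad\text{and}\qquad X(z)\le V+W.
\ee
On this event, $X_{0,v}+X_{v,z}\le X(z)$ implies that
\be\label{FB}
X_{0,v}\le X_{0,u}+2W,\qquad X_{v,z}\le X_{u+y,z}+2W\qquad\text{for }v\in U_1\cup U_2\cup U_3.
\ee

The event $\{w\ge tW\}$ is increasing and depends only on the weights in $U$. By the Harris inequality and Strassen's theorem, these weights can be raised so that their new law is $\P(\,\cdot\mid w\ge tW)$. Do this in $U_1$ and in $U_3$ with $t=18$. Then, separately for each $j\le m$, do it in $U_2$ with $t=t_j$. All the auxiliary randomness is independent. We obtain environments $\w^1,\dots,\w^m\ge\w$. They agree with $\w$ outside the three regions, and with each other outside $U_2$. The law of each $\w^j$ has density at most $e^{C_4L}$ with respect to $\P$. A superscript $j$ will denote evaluation in $\w^j$.

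By \eqref{wk} and Lemma \ref{lm:bk}, each of the following $m+2$ statements fails with probability at most $e^{-L}$:
\begin{enumerate}[{\rm(a)}]
\item $w_2^j<(\psi(t_j)+1)W$, for $j=1,\dots,m$;
\item for $k=1,3$, after the modification there are no $k_0$ vertex-disjoint paths that have both endpoints in $U_k$ and $\hat X\ge W$.
\end{enumerate}
So \eqref{good}, (a) and (b) hold together with probability at least $1/2$. We work on this event in Step 4. On it $w_k^j\ge17W$ for all $j$ and $k$, the values $w_1^j$ and $w_3^j$ do not depend on $j$, and $w_2^{j+1}\ge w_2^j+17W$.

\emph{Step 4. Two geodesics that agree outside the window.} Join $0$, $u$, the three paths that realize the $w^j_k$, then $u+y$ and $z$. The four connections and the three old entry weights cost at most $W$ each. Thus
\[
X^j(z)\ge V-7W+w_1^j+w_2^j+w_3^j.
\]
Conversely, let $\pi$ be any path from $0$ to $z$. If it visits $U_k$, let $\pi_k$ be its segment between the first and last visits. The remaining vertices have unchanged weights. So \eqref{good} and \eqref{FB} give
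\[
X^j(\pi)\le V+9W+\sum_{k\in\{1,2,3\}:\ \pi\text{ visits }U_k}\hat X^j(\pi_k).
\]
These two bounds have two consequences. First, $X^{j'}(z)-X^j(z)\ge W\ge s$ for $j'>j$. Second, the selected geodesic $\gamma^j$ from $0$ to $z$ in $\w^j$ visits all three regions, and $\hat X^j(\gamma^j_k)\ge w^j_k-16W\ge W$.

If $\gamma_1^j$ and $\gamma_1^{j'}$ share a vertex, then $\gamma^j$ and $\gamma^{j'}$ coincide up to that vertex, because the environments agree up to its level. By (b), the paths $\gamma^1,\dots,\gamma^m$ therefore have fewer than $k_0$ different restrictions to the levels $\le(i-1)|y|$. In the same way, they have fewer than $k_0$ different restrictions to the levels $\ge i|y|$. Since $m=k_0^2$, there are $j<j'$ for which both restrictions agree. Thus the sequence $H^{j'}-H^j$ vanishes before index $i$, and from index $i$ on it equals a constant that is at least $s$.

\emph{Step 5. The contradiction.} We use Lemma \ref{lm:rough} with $\eta=s/2$. For a central index $i$, Step 4 shows that with probability at least $1/2$, the index $i$ is rough for some $H^j$. By the density bound, $\P(i\text{ is rough for }H)\ge e^{-C_4L}/(2m)$. At least half of the indices are central. Average over $i$, and use \eqref{osc} and Lemma \ref{lm:rough}(ii):
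\[
\frac{e^{-C_4L}}{4m}\le e^{-(C_4+1)L}+(5/2)^{4A'}(4/5)^{n/8}\le\bigl(1+(5/2)^{4A'}\bigr)e^{-(C_4+1)L}.
\]
This is false for large $L$.
\end{proof}

\begin{proposition}\label{pr:ind}
For all large $L$ and every tilt, there are good radii $L^2=r_0<r_1<\dotsb$ with $e^L\le r_{k+1}/r_k\le e^{C_2L}$ and $\sigma(Dr_{k+1})\ge2\sigma(Dr_k)$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lm:two} to the trivial pair and $(L^2,\sigma(DL^2))$. Here $\Gamma\le CL^2\le e^L$, so $L^2$ is a good radius.

Now let $r$ be good, and put $\rho_j=e^{jL}r$ and $s_j=\sigma(D\rho_j)$. Let $A_1\ge C_2+1$ be a large constant. Proposition \ref{pr:grow} with $A=A_1^{C_2}$ gives $j\in\{1,\dots,C_2\}$ with $s_j\ge A_1s_{j-1}$.

If $j=1$, let $\tilde s=s_0$. If $j>1$, let $\tilde s=DC_*s_{j-1}$ and apply Lemma \ref{lm:two} to $(r,s_0)$ and $(\rho_{j-1},\tilde s)$. In this application $\Gamma\le e^{C_2L}$ for large $L$, by the regularity of $(r,s_0)$. In both cases the pair $(\rho_{j-1},\tilde s)$ has a connection cost of size at most $C\tilde s$, and $\sigma(t\rho_{j-1})\le C\sqrt t\,\tilde s$ for $t\ge1$. This $C$ does not depend on $A_1$.

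So if $A_1$ is large, Lemma \ref{lm:two} applies to $(\rho_{j-1},\tilde s)$ and $(\rho_j,s_j)$. Now $\Gamma=e^L$, because $s_j/\tilde s\le Ce^{L/2}$. Hence $(\rho_j,s_j)$ is regular. Finally, $\log\rho_j\le s_0+C_2L\le A_1s_0\le s_j$. Thus $\rho_j$ is the next good radius.
\end{proof}

Choose a constant $\tau$ such that $4\E\bar Y\le(\tau-1)s$ for all good radii. We now fix $L$ so that Proposition \ref{pr:ind} holds, and Lemma \ref{lm:rise} holds for this $\tau$. From here on constants may depend on $L$.

\begin{proof}[Proof of Theorem \ref{th:fl}]
The lower bound in (i) follows from the doubling in Proposition \ref{pr:ind}. The upper bound follows from the regularity of a good radius comparable to $m$.

By \eqref{M+}, $\sz{X(x)+\frac12\delta(x)}\le C\sigma(n)$ for $|x|\le n$. Lemma \ref{lm:two}(iii), applied to the trivial pair and $(n,\sigma(Dn))$, gives
\be\label{low}
\sz{X(x)^-}\le C(\delta(x)+\sigma(n)\log n).
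\ee
These two bounds prove (ii).

For (iii), take a good radius $r$ comparable to $|x|$ and small enough that $x_0=2\bar p$ satisfies $|x_0|\le|x|$. The variable $X_{-\bar p,\bar p}$ is at least $w$ minus two translates of $\bar Y$. By the Harris and Markov inequalities, $\P(X(x_0)\ge s)\ge\frac12\P(w\ge\tau s)\ge c$. Hence $\E X(x_0)^+\ge c\sigma(|x|)$.

Build a path from the origin in stages. From the current point $u$, if $X_{u,u+x_0}>0$, follow geodesics to $u+x_0$ and then to $u+x_0+x$. Otherwise follow a geodesic to $u+x$. A stage inspects no weight beyond its final level. So the gains in $X$ are i.i.d., with mean at least $\E X(x_0)^+-2\E X(x)^-$. The total gain of $k$ stages is at most $\max_{|v|\le2k|x|}X(v)$. By \eqref{max} and (i), this has mean $o(k)$. Therefore $\E X(x)^-\ge\frac12\E X(x_0)^+\ge c\sigma(|x|)$.

Also $\E X(x)^-\ge\delta(x)$. By \eqref{low}, the $L^2$ norm of $X(x)^-$ is thus at most $C\log|x|$ times its mean. The Paley--Zygmund inequality gives (iii).
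\end{proof}

\section{Long geodesics rarely turn at the origin}\label{s:turn}

We first treat the geodesics that belong to one tilt. Throughout this section $n$ is a large integer.

\begin{lemma}\label{lm:hub}
Fix a tilt $h$ and let $\cC=\{z\in\R^d_{\ge0}:|z|=3n,\ \delta(z)\le\sigma(n)\}$. Let $\cG$ be the set of selected geodesics $\gamma^{u,u+y}$ with lattice points $u\in\cC-\cC$ and $y\in\cC$.
\begin{enumerate}[{\rm(i)}]
\item With probability at least $1-n^{-d}$, the paths of $\cG$ have at most $(\log n)^C$ different restrictions to the levels $[n-1,2n+1]$.
\item If some $y\in\cC\cap\Z^d$ has $y_j\ge1$, then $h_j\le C\sigma(n)\log^2n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{th:fl}(i)--(ii), \eqref{tail} and a union bound, the following holds with probability at least $1-\frac12n^{-d}$. In the ball $\{|v|\le9n\}$, all weights are at most $C\log n$ and all $u\le v$ satisfy
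\be\label{up}
X_{u,v}\le-\tfrac12\delta(v-u)+C\sigma(n)\log n.
\ee
In addition, every $\gamma\in\cG$ has $X(\gamma)\ge-C\sigma(n)\log^2n$. We work on this event.

Consider a segment from $u$ to $v$ of a path in $\cG$. Apply \eqref{up} to the two complementary segments, and then to the segment itself. This gives
\be\label{seg}
X_{u,v}\ge-C\sigma(n)\log^2n,\qquad\delta(v-u)\le C\sigma(n)\log^2n .
\ee
The first inequality, applied to a single step $e_j$, proves (ii).

Let $m=\fl{n/\log^5n}$, and fix $\fl{(n-1)/m}$ consecutive blocks of $m$ steps within the levels $[0,n-1]$. By \eqref{seg} and Theorem \ref{th:fl}(i), each $\gamma\in\cG$ crosses some block along a segment $\pi$ with
\[
X(\pi)\ge-C\frac mn\,\sigma(n)\log^2n\ge-C\sigma(m)(\log n)^{-1/2}\ge-\e\sigma(m).
\]
Here $\e>0$ is a small constant, fixed below.

Take a good radius $r$ comparable to $m/\log n$, and use the cells of the pair $(r,\sigma(Dr))$. Its connection cost has size at most $C(\log n)^{-\alpha}\sigma(m)$. By \eqref{seg}, the paths of $\cG$ lie in a deterministic collection of $(\log n)^C$ cells. Sort the segments $\pi$ into $(\log n)^C$ classes, according to their block and the cells $a+\cB$ and $a'+\cB$ of their endpoints.

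Fix a class. Let $F$ be the event that some path across this block from $a+\cB$ to $a'+\cB$ has $X\ge-2\e\sigma(m)$. On $F$,
\[
X_{a-p,a'+p}\ge-2\e\sigma(m)-Y_1-Y_2,
\]
where $Y_1,Y_2$ are translates of the connection cost. The probability that $Y_1+Y_2>\e\sigma(m)$ is at most $C\exp\{-c(\log n)^\alpha\}$. The displacement $a'-a+2p$ has length $m+O(r)$. If $\e$ is small, Theorem \ref{th:fl}(iii) gives $X_{a-p,a'+p}\le-4\e\sigma(m)$ with probability at least $c/\log^2n$. Hence $\P(F)\le1-c/\log^2n$. By Lemma \ref{lm:bk}, outside an event of probability $\exp\{-c\log^2n\}$, no class has $k=\ce{\log^4n}$ vertex-disjoint paths that realize its event $F$.

By \eqref{up}, every crossing in the ball has $X\le C\sigma(m)(\log n)^{7/2}$. So with $K=\ce{\log^8n}$, any $K$ vertex-disjoint crossings of one class have total value at most
\[
Ck\sigma(m)(\log n)^{7/2}-2\e(K-k)\sigma(m)<-K\e\sigma(m).
\]
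There are at most $n^C$ segments $\pi$. By Lemma \ref{lm:flow}, those of each class are met by a set of at most $CK\log n$ vertices. Thus $(\log n)^C$ vertices in the levels $[0,n-1]$ meet all paths of $\cG$. The same argument applies to the levels $[2n+1,3n]$. A selected geodesic is determined between any two of its vertices, and (i) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:turn}]
Let $\cT$ be the set of vertices in the levels $[n,2n]$ at which some selected geodesic from level $0$ to level $3n$ turns. The probability that $x\in\cT$ depends only on $\ell(x)$. For $\ell(x)\in[n,2n]$ it is at least the probability in the theorem, for any $N\ge2n$. So it is enough to prove that
\be\label{goal}
\sum_{t=n}^{2n}\P(te_1\in\cT)\le(\log n)^Cn^{1-\alpha}.
\ee
A geodesic whose displacement $y$ has a zero coordinate is a geodesic of a lower-dimensional model. That dimension is at least two if the geodesic turns. Taking the smallest $\alpha$ over the dimensions $2,\dots,d$, and using symmetry, we may restrict to $y\in\Z^d_{>0}$ with $|y|=3n$ and $y_1=\max_jy_j$.

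\emph{Step 1. Types.} For each such $y$ choose a tilt $h^y$ whose function $\delta_y$ vanishes at $y$. Then $h^y_jy_j\le g(y)\le Cn$, and in particular $h_1^y\le C$. Let $s$ be the largest power of two with $s\le\sigma_{h^y}(n)$. For $j\ge2$ let $H_j$ be the smallest power of two with $H_j\ge h_j^y\vee1$. Call $(s,H_2,\dots,H_d)$ the \emph{type} of $y$. By Theorem \ref{th:fl}(i) and Lemma \ref{lm:hub}(ii),
\be\label{type}
cn^\alpha\le s\le C\sqrt n,\qquad H_j\le Cs\log^2n,\qquad1\le y_j\le Cn/H_j .
\ee
There are at most $(\log n)^C$ types, so we fix one. Let $H_*=\min_{j\ge2}H_j$. A path whose displacement has this type turns at most $2\sum_{j\ge2}y_j\le Cn/H_*$ times.

\emph{Step 2. Packing the tilts.} Identify the hyperplane $\{\ell=0\}$ with $\R^{d-1}$ by dropping the first coordinate. On it $h^y$ acts as $\bar h^y=(h_j^y-h_1^y)_{j\ge2}$. Define
\begin{gather*}
\cC_y=\{z\in\R^d_{\ge0}:|z|=3n,\ \delta_y(z)\le s\},\qquad\cD_y=\cC_y-\cC_y,\qquad\cS_y=\cD_y\cap\Z^d,\\
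\cP_y=\{k\in\R^{d-1}:|k\cdot v|\le s/4\text{ for all }v\in\cD_y\}.
\end{gather*}
For $t=cs/H_j$, both $(1-\frac t{3n})y+te_j$ and $(1-\frac t{3n})y+te_1$ lie in $\cC_y$. So $\cD_y$ contains $t(e_j-e_1)$, and $\bar h^y+\cP_y\subset\prod_{j\ge2}[-CH_j,CH_j]$.

By John's ellipsoid theorem, the product of the volumes of a symmetric convex body and its polar is at least a dimensional constant. Hence $\vol(\cD_y)\vol(\cP_y)\ge cs^{d-1}$. Some translate of $\frac12\cD_y$ contains at least $\vol(\frac12\cD_y)$ lattice points, and their differences lie in $\cS_y$. So $\#\cS_y\ge c\vol(\cD_y)$.

Let $\cY$ be a maximal set of points $y$ of our type for which the sets $\bar h^y+\cP_y$ are disjoint. Then
\be\label{pack}
\sum_{y\in\cY}\frac1{\#\cS_y}\le\frac C{s^{d-1}}\sum_{y\in\cY}\vol(\cP_y)\le C\prod_{j\ge2}\frac{H_j}s\le(\log n)^C\frac{H_*}s,
\ee
where the last step uses \eqref{type}.

We claim that every $y'$ of our type lies in $\cC_y$ for some $y\in\cY$. By maximality, $\bar h^y+k=\bar h^{y'}+k'$ for some $y\in\cY$, $k\in\cP_y$ and $k'\in\cP_{y'}$. Convexity gives $y+\frac s{s+\delta_y(y')}(y'-y)\in\cC_y$. Hence $|k\cdot(y'-y)|\le\frac14(s+\delta_y(y'))$, and similarly for $k'$. Therefore
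\[
\delta_y(y')+\delta_{y'}(y)=(h^y-h^{y'})\cdot(y'-y)\le\tfrac14\bigl(2s+\delta_y(y')+\delta_{y'}(y)\bigr).
\]
This gives $\delta_y(y')\le s$, as claimed.

\emph{Step 3. Counting.} For $y\in\cY$, let $\cT_y$ be the part of $\cT$ that comes from displacements of our type in $\cC_y$. Let $\cT_y(S)$ be the part of $\cT_y$ that comes from starting points in $S$. By Lemma \ref{lm:hub}(i) and Step 1,
\[
\E\,\#\cT_y(\cS_y)\le(\log n)^Cn/H_*.
\]
The exceptional event of that lemma contributes only a constant here, since $\#\cT_y(\cS_y)\le Cn^d$ always.

A vertex of $\cT_y$ belongs to $\cT_y(v+\cS_y)$ for at least $\#\cS_y$ lattice points $v$ of level $0$. Translation invariance gives
\[
\sum_{t=n}^{2n}\P(te_1\in\cT_y)\le\frac{\E\,\#\cT_y(\cS_y)}{\#\cS_y}.
\]
By \eqref{pack}, the sum of these bounds over $y\in\cY$ is at most $(\log n)^Cn/s$. Since $s\ge cn^\alpha$, summing over the types proves \eqref{goal}.
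\end{proof}

\appendix

\section{Percolation estimates}

The Harris inequality states that increasing functions of independent real variables are nonnegatively correlated. We also use the following form of the van den Berg--Kesten inequality \cite{BK}.

\begin{lemma}\label{lm:bk}
For $i\le k$, let $\Pi_i$ be a finite family of finite subsets of $\Z^d$. Give $S\in\Pi_i$ the value $V_i(S)=c_{i,S}+\sum_{x\in S}\w_x$, and let $V_i=\max_SV_i(S)$. Let $\Phi:\R^k\to\R$ be the sum or the minimum of the coordinates. Then the maximum of $\Phi(V_1(S_1),\dots,V_k(S_k))$ over pairwise disjoint $S_i\in\Pi_i$ is stochastically dominated by $\Phi(V_1',\dots,V_k')$, where the $V_i'$ are independent and $V'_i$ has the law of $V_i$.
\end{lemma}

\begin{proof}
One site at a time, replace $\w_x$ by $k$ independent copies, one for each family. Condition on all other variables. A disjoint tuple uses $x$ at most once. So the event that the maximum exceeds $t$ has the form $\bigcup_i\{\text{the $i$th copy lies in }I_i\}$, where the $I_i\subset\R$ are increasing sets, and hence nested. Its probability is $\max_i\P(\w_0\in I_i)$ before the replacement and at least this afterwards. At the end, drop the disjointness constraint.
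\end{proof}

In oriented site percolation with density $p'<p_c(d)$,
\be\label{decay}
\P(\text{an open path of length $n$ starts at the origin})\le C(p')e^{-c(p')n}
\ee
by \cite{AB}. By reflection the same holds for paths that end at the origin.

\begin{lemma}\label{lm:top}
There is $b'>\max_{|z|=1}g(z)$ with $\P(\w_0>b')>0$.
\end{lemma}

\begin{proof}
We may assume that $\bar b=\operatorname{ess\,sup}\w_0$ is finite. By \eqref{decay}, $\chi=\sum_y\P(0\leadsto y)e^{\e|y|}\in[1,\infty)$ for some $\e>0$. A path with fewer than $k$ low vertices splits into at most $k$ segments with high interiors, and these interiors lie on disjoint levels. So the probability that such a path of length $n$ starts at $0$ is at most $k\chi^ke^{-\e n}$. This tends to zero for $k=\fl{\e'n}$ with $\e'>0$ small. Hence $g(z)\le\bar b-\e'(\bar b-b)<\bar b$ for $|z|=1$.
\end{proof}

\section{Combinatorial lemmas}

\begin{theorem}[Necklace splitting, Alon \cite{alon}]\label{th:alon}
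A word that contains the letter $i$ exactly $ka_i$ times, for $1\le i\le d$, can be cut in at most $d(k-1)$ places so that the pieces form $k$ groups, each of which contains the letter $i$ exactly $a_i$ times for every $i$.
\end{theorem}

Divide $\{1,\dots,3^n\}$ repeatedly into thirds. Each index lies in $n$ of the resulting triadic intervals of length at least $3$. Call an index \emph{central} if it lies in the middle third of at least $n/4$ of them. For large $n$ at least half of the indices are central, by the law of large numbers.

Fix $\eta>0$ and a real sequence $H=(H_i)_{i\le3^n}$. A triadic interval is \emph{unbalanced} if the maxima of $H$ over its left and right thirds differ by at least $\eta$. An index is \emph{rough} for $H$ if it lies in at least $n/8$ unbalanced intervals.

\begin{lemma}\label{lm:rough}
{\rm(i)} Let $i$ be central. Suppose that $H'-H$ vanishes before $i$, and from $i$ on equals a constant that is at least $2\eta$. Then $i$ is rough for $H$ or for $H'$.

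{\rm(ii)} If $\max_i|H_i|\le B$, then the fraction of rough indices is at most $(5/2)^{2B/\eta}(4/5)^{n/8}$.
\end{lemma}

\begin{proof}
(i) Every triadic interval with $i$ in its middle third is unbalanced for $H$ or for $H'$.

(ii) In each unbalanced interval, mark the outer third with the smaller maximum. For a uniformly random index, let $N$ be the number of unbalanced intervals that contain it, and $N'$ the number of marked thirds that contain it. Each passage to a marked third lowers the maximum by at least $\eta$, so $N'\le2B/\eta$. Since $\frac13\cdot\frac12+\frac23\cdot\frac54=1$, revealing the index one ternary digit at a time shows that $\E[(1/2)^{N'}(5/4)^{N-N'}]=1$. Hence $\E(5/4)^N\le(5/2)^{2B/\eta}$. Apply Markov's inequality.
\end{proof}

\begin{lemma}\label{lm:flow}
Let $\Pi$ be a finite nonempty set of paths between two given levels, each with $X(\pi)\ge-t$, and let $K\ge1$ be an integer. Then at least one of the following holds.
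\begin{enumerate}[{\rm(a)}]
\item Some set of at most $1+K\log\#\Pi$ vertices meets every path of $\Pi$.
\item The union of the paths of $\Pi$ contains $K$ vertex-disjoint paths between the two levels whose values of $X$ have sum at least $-Kt$.
\end{enumerate}
\end{lemma}

\begin{proof}
As long as some vertex lies on more than a fraction $1/K$ of the remaining paths, select it and discard those paths. If this exhausts $\Pi$, then (a) holds. Otherwise, $K$ times the uniform mixture of the remaining paths is a flow of value $K$ that sends at most one unit through each vertex. The quantity $X$ is a sum over edges, and its total for this flow is at least $-Kt$. A maximum-weight flow problem with integer value and integer capacities has an integral optimum. This optimum gives (b).
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AB} M.~Aizenman and D.~J.~Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.} 108, 1987.
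\bibitem{alex97} K.~S.~Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25, 1997.
\bibitem{alex23} K.~S.~Alexander. Geodesics, bigeodesics, and coalescence in first passage percolation in general dimension. \emph{Electron. J. Probab.} 28, 2023.
\bibitem{alon} N.~Alon. Splitting necklaces. \emph{Adv. Math.} 63, 1987.
\bibitem{BBS} M.~Bal\'azs, O.~Busani and T.~Sepp\"al\"ainen. Non-existence of bi-infinite geodesics in the exponential corner growth model. \emph{Forum Math. Sigma} 8, 2020.
\bibitem{BHS} R.~Basu, C.~Hoffman and A.~Sly. Nonexistence of bigeodesics in planar exponential last passage percolation. \emph{Comm. Math. Phys.} 389, 2022.
\bibitem{BC} E.~Bates and S.~Chatterjee. Fluctuation lower bounds in planar random growth models. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56, 2020.
\bibitem{BK} J.~van den Berg and H.~Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22, 1985.
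\bibitem{BL} S.~Bobkov and M.~Ledoux. Poincar\'e's inequalities and Talagrand's concentration phenomenon for the exponential distribution. \emph{Probab. Theory Related Fields} 107, 1997.
\bibitem{BDH} G.~Brito, M.~Damron and J.~Hanson. Absence of backward infinite paths for first-passage percolation in arbitrary dimension. \emph{Ann. Probab.} 51, 2023.
\bibitem{burago} D.~Burago. Periodic metrics. \emph{Adv. Soviet Math.} 9, 1992.
\bibitem{BS} O.~Busani and T.~Sepp\"al\"ainen. Non-existence of bi-infinite polymers. \emph{Electron. J. Probab.} 27, 2022.
\bibitem{GJR} S.~Groathouse, C.~Janjigian and F.~Rassoul-Agha. Non-existence of non-trivial bi-infinite geodesics in geometric last passage percolation. arXiv:2112.00161.
\bibitem{JRS} C.~Janjigian, F.~Rassoul-Agha and T.~Sepp\"al\"ainen. Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433.
\bibitem{kesten} H.~Kesten. Aspects of first passage percolation. In \emph{Lecture Notes in Math.} 1180. Springer, 1986.
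\bibitem{martin} J.~B.~Martin. Limiting shape for directed percolation models. \emph{Ann. Probab.} 32, 2004.
\bibitem{openai} OpenAI. No bigeodesics in planar first-passage percolation. Preprint, September 2026, \texttt{github.com/openai/math}.
\end{thebibliography}

\end{document}
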